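\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Xb}{\bar{X}}
\newcommand{\Hom}{\textup{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Griff}{\textup{Griff}}
\newcommand{\CH}{\textup{CH}}
\newcommand{\SO}{\textup{SO}}
\newcommand{\Hnr}{H^3_{\textup{nr}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Vanishing cycles and the Griffiths group]{Vanishing cycles and the Griffiths group of threefolds of Kodaira dimension zero}
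\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective threefold of Kodaira dimension zero with no nonzero holomorphic $3$-form. We prove that every $1$-cycle on $X$ that is homologous to zero is algebraically equivalent to zero. More precisely, the unramified cohomology $\Hnr(X,\Z)$ vanishes, as the generalized Bloch conjecture predicts. In the main case, that of irregularity zero, the proof uses no information on zero-cycles. It moves curves along the locus of Hodge classes on hyperplane sections of a minimal model, and it uses the topological Abel-Jacobi map to reach the integral statement.
\end{abstract}

\maketitle

\section{Introduction}

On a smooth complex projective curve, every divisor of degree zero can be deformed to zero, and by Jacobi's inversion theorem every point of the Jacobian is the Abel-Jacobi image of such a divisor. Both statements fail for $1$-cycles on threefolds. Holomorphic $3$-forms are expected to be the only cause of this failure. We confirm the expectation in Kodaira dimension zero.

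\subsection{The Griffiths Group}
Let $X$ be a smooth complex projective threefold. Its \emph{Griffiths group} $\Griff(X)$ is the group of $1$-cycles homologous to zero, modulo algebraic equivalence. Griffiths' Abel-Jacobi map sends cycles homologous to zero to the intermediate Jacobian $J(X)=H^3(X,\R)/H^3(X,\Z)$. Let $N^1H^3$ denote the classes that vanish on some dense Zariski open subset of $X$. The images of the algebraically trivial cycles form the subtorus $J_{\textup{alg}}(X)$ defined by $N^1H^3(X,\Q)$.

The two failures above are measured by a single birational invariant, the third unramified cohomology group. By Bloch and Ogus \cite{BO}, it fits into an exact sequence
\begin{equation}\label{eq:BO}
0\to H^3(X,\Z)/N^1H^3(X,\Z)\to \Hnr(X,\Z)\to \Griff(X)\to 0.
\end{equation}
The left term is nonzero whenever $p_g(X)=h^{3,0}(X)$ is positive. The right term is nonzero for a very general quintic \cite{Griffiths}, and has infinite rank for very general non-rigid Calabi-Yau threefolds \cite{Clemens, VoisinCY}.

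\begin{conjecture}[cf.\ {\cite[Section 4]{CTV}}]\label{conj}
If $p_g(X)=0$, then $\Hnr(X,\Z)=0$.
\end{conjecture}

Bloch and Srinivas showed that $\Hnr(X,\Z)=0$ when $\CH_0(X)_{\Q}$ is supported on a surface (\cite{BS}, see also \cite[Proposition 3.3]{CTV}). The generalized Bloch conjecture predicts that this happens whenever $p_g(X)=0$. Thus Conjecture \ref{conj} holds in Kodaira dimension $-\infty$, where $X$ is uniruled. It also holds for special threefolds whose zero-cycles have been computed, such as Kummer threefolds \cite{BS} and quotients of certain complete intersections \cite{VoisinAut, Hu}. A proof of Bloch's conjecture for surfaces has recently been announced \cite{OpenAI}, but the threefold case is open.

\subsection{Topological Abel-Jacobi Map}
Another way to reach curves on $X$ is through the surfaces that contain them. Let $Y\subseteq X$ be a smooth surface, and let $V_Y$ be the kernel of the Gysin map $H^2(Y,\Q)\to H^4(X,\Q)$. There is a residue sequence
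\begin{equation}\label{eq:residue}
H^3(X,\Q)\to H^3(X\setminus Y,\Q)\to V_Y(-1)\to 0.
\end{equation}
The middle term has weights $3$ and $4$, so the residue map has a unique real section $s_{\R}$ compatible with the Hodge filtrations. Comparing it with an integral section $s_{\Z}$ gives Schnell's \emph{topological Abel-Jacobi map} $\gamma\mapsto s_{\R}(\gamma)-s_{\Z}(\gamma)$. Zhang \cite{Zhang} proved that for hyperplane sections it coincides with the map introduced by Zhao \cite{Zhao}. It varies continuously with $Y$. On Hodge classes it agrees, up to sign, with Griffiths' map (\cite[Section 9]{Jannsen}, \cite{Zhang}).

A Hodge class in $V_Y$ is the class of a divisor, so it defines a $1$-cycle on $X$. This cycle moves in an algebraic family as long as the class remains Hodge, which imposes $h^{2,0}(V_Y)$ conditions on $Y$.

\subsection{Main Theorem}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth complex projective threefold of Kodaira dimension zero with $p_g(X)=0$. Then $\Hnr(X,\Z)=0$. In particular, homological and algebraic equivalence coincide for $1$-cycles on $X$ with integer coefficients.
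\end{theorem}

By \eqref{eq:BO}, the theorem also contains Jacobi inversion, $J_{\textup{alg}}(X)=J(X)$. Its main content is the vanishing of the Griffiths group, which has the following consequences.

\begin{corollary}\label{cor:CY}
Let $X'$ be a smooth complex projective threefold with trivial canonical bundle, and let $G$ be a finite group of automorphisms acting nontrivially on $H^{3,0}(X')$. For every $1$-cycle $z$ homologous to zero, $\sum_{g\in G}g_*z$ is algebraically equivalent to zero. In particular, an involution that changes the sign of the $3$-form acts as $-1$ on $\Griff(X')$.
\end{corollary}

\begin{corollary}\label{cor:finite}
For $X$ as in Theorem \ref{thm:main}, the group $\CH^2(X)/n$ is finite for every $n\ge 1$.
\end{corollary}

This finiteness fails for very general abelian threefolds \cite{TotaroChow}. We do not prove that $\CH_0(X)$ is supported on a surface, and our method does not extend to positive Kodaira dimension.

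The proof starts from a count. Suppose that $X$ has irregularity zero. On a minimal model, a sufficiently ample linear system satisfies
\begin{equation}\label{eq:count-intro}
\dim|Y|=h^{2,0}(V_Y)+2\chi(\cO_X)-1>h^{2,0}(V_Y).
\end{equation}
So every Hodge class moves. The difficulty is that the class of a given curve, on a surface of large degree, stays Hodge on a locus of much larger dimension than expected. Such a locus is not stable when the class is perturbed.

To remove the excess, we deform a double cover of the surface to a surface of twice the degree, and add an anti-invariant class. This only doubles the element of $\Griff(X)\otimes\Q$, and we show that it produces a locus of the expected dimension. Every nearby rational class is then Hodge on a nearby surface, so it also defines an element of $\Griff(X)\otimes\Q$. The resulting function is homogeneous of degree one, constant in the anti-invariant directions, and invariant under a large monodromy group. These three properties force it to vanish at the class we started from. Finally, the topological Abel-Jacobi map lets us pass from rational to real classes. This gives Jacobi inversion, and with it the integral statement.

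Several ideas come from earlier work. Voisin \cite{VoisinAut} used an inequality like \eqref{eq:count-intro} to produce families of curves on quintics with an involution; see also \cite{Bardelli}. Noether-Lefschetz loci were applied to the integral Hodge conjecture for threefolds by Voisin \cite{VoisinIHC} and, on minimal models with $p_g=1$, by Totaro \cite{TotaroIHC}. The use of Ax-Schanuel theorems to construct Hodge loci of the expected dimension follows \cite{BKU, ES, KU}.

\textbf{Structure of the paper.} Section \ref{sec:prelim} reduces to irregularity zero and collects facts on the locus of Hodge classes. Section \ref{sec:double} studies the degeneration to a double cover. In Section \ref{sec:griff} we show that $\Griff(X)$ is torsion, and in Section \ref{sec:proof} we prove Theorem \ref{thm:main} and its corollaries. Appendix \ref{app:moving} moves cycles away from terminal singularities. Appendix \ref{app:inf} contains two infinitesimal computations.

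\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is as in Theorem \ref{thm:main}. The \emph{connected monodromy group} of a local system is the identity component of the Zariski closure of its monodromy group.

\subsection{Minimal Models}
By the minimal model program and abundance for threefolds \cite{Mori, KawamataAb}, $X$ is birational to a projective variety $\Xb$ with terminal singularities and torsion canonical class. The singular set $\Sigma$ is finite, and the singularities are rational. Since $\Hnr$ is a birational invariant, we may assume that there is a morphism $\mu:X\to\Xb$ which is the blow-up of an ideal cosupported on $\Sigma$. We regard $X^{\circ}=\Xb\setminus\Sigma$ as an open subset of $X$.

\begin{lemma}\label{lem:irregular}
Theorem \ref{thm:main} holds if $h^{1,0}(X)>0$.
\end{lemma}
\begin{proof}
The Albanese map of $\Xb$ is an \'etale fiber bundle \cite[Theorem 8.3]{Kawamata}. As the singularities are isolated, $\Xb$ is smooth. By the Bochner principle \cite{Beauville}, $A=\textup{Aut}^0(\Xb)$ is an abelian variety and $A\to\textup{Alb}(\Xb)$ is an isogeny. Let $G$ be its kernel and let $F$ be a fiber of the Albanese map. Then $\Xb=(F\times A)/G$, where $G$ acts diagonally, by translations on $A$.

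A resolution of $F/G$ has $p_g=0$ and Kodaira dimension at most zero. It is a rational curve or a surface covered by \cite{BKL}. Hence $\CH_0(F/G)_{\Q}$ is supported on a divisor. Let $D\subseteq F$ be its preimage. Translation by a torsion point acts trivially on $\CH_0(A)_{\Q}$. So for each $a\in A$, the map $\CH_0(F)_{\Q}\to\CH_0(\Xb)_{\Q}$ induced by $a$ factors through $\CH_0(F/G)_{\Q}$. Thus $\CH_0(\Xb)_{\Q}$ is supported on the surface $A\cdot D$, and the theorem of Bloch and Srinivas applies.
\end{proof}

From now on we assume $h^{1,0}(X)=0$. Then $\chi(\cO_X)=1+h^{2,0}(X)$, so
$$e:=2\chi(\cO_X)-1\ge 1.$$
Let $\omega$ be the dualizing sheaf of $\Xb$. Fix a very ample line bundle $\cO(1)$ on $\Xb$ and put $L=\cO(k)$. We always assume that $k$ is sufficiently large, in terms of $\Xb$ and $\cO(1)$.

\subsection{Vanishing Cohomology}
Let $Y$ be a smooth projective surface with a finite morphism $\nu:Y\to X^{\circ}$. Its \emph{vanishing cohomology} $V_Y\subseteq H^2(Y,\Q)$ is the orthogonal complement of $\nu^*H^2(X,\Q)$. It is polarized by the intersection form $(\ ,\ )$, which is negative definite on its real $(1,1)$-classes. A smooth member of $|L|$ avoids $\Sigma$, so the definition applies to it.

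\begin{lemma}\label{lem:count}
Let $S=\{s=0\}$ be a smooth member of $|L|$. The map $\eta\mapsto\Res(\eta/s)$ is an isomorphism $H^0(\Xb,\omega\otimes L)\cong V_S^{2,0}$, and
$$\dim|L|=h^{2,0}(V_S)+e,\qquad h^{2,0}(V_S)=\tfrac16L^3+O(k),\qquad \dim V_S=L^3+O(k).$$
\end{lemma}
\begin{proof}
The first claim follows from the residue sequence on $X$, since $p_g(X)=0$ and $\mu_*K_X=\omega$. As $K_X\cdot L^2=0$, the polynomial $\chi(L^t)$ has no quadratic term. Serre vanishing and Serre duality give
$$h^0(L)-h^0(\omega\otimes L)=\chi(L)+\chi(L^{-1})=2\chi(\cO_X).$$
The estimates follow from Riemann-Roch, from $b_1(S)=0$, and from $c_2(S)=L^3+c_2(X)\cdot L$.
\end{proof}

A Hodge class $\gamma\in V_Y$ is the class of a $\Q$-divisor $D$, and $\nu_*D$ is homologous to zero. We write
$$\phi(Y,\gamma)=[\nu_*D]\in\Griff(X)_{\Q}.$$

\begin{proposition}\label{prop:generate}
Every element of $\Griff(X)_{\Q}$ is, for all sufficiently large $k$, a sum of elements $\phi(S,\alpha)$ with $S\in|L|$ smooth and $\alpha\in V_S$ a Hodge class.
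\end{proposition}
\begin{proof}
By Proposition \ref{prop:moving}, the element is represented by a combination $z$ of complete curves in $X^{\circ}$. Let $h=\mu^*c_1(\cO(1))$. We smooth the curves as in \cite{Kleiman}. If $C\subseteq X^{\circ}$ is an integral curve, the kernel of a surjection $\cO(-j)^{\oplus(r+1)}\to\mathcal I_C$ is locally free of rank $r$ on $\Xb$. Let $\mathcal F$ be a globally generated twist of it. Then $[C]\equiv -c_2(\mathcal F)$ modulo $\Q h^2$. The class $c_2(\mathcal F)$ is represented by the degeneracy locus of $r-1$ general sections, which is a smooth curve in $X^{\circ}$.

So modulo $\Q h^2$ we may assume that every component $C$ of $z$ is smooth. For large $k$, such a curve lies on a smooth $S\in|L|$. In $H^2(S,\Q)$ write $[C]=\alpha+D|_S$, with $\alpha\in V_S$ and $D$ a $\Q$-divisor on $X$. Summing over the components, we get $z=\sum\phi(S_i,\alpha_i)+D'\cdot h$ modulo algebraic equivalence, for some $\Q$-divisor $D'$. Then $D'\cdot h$ is homologous to zero, so the class of $D'|_S$ lies in $V_S\cap V_S^{\perp}=0$. Hence $D'\cdot h$ is algebraically trivial with rational coefficients.
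\end{proof}

\subsection{The Locus of Hodge Classes}\label{sec:locus}
Let $\V$ be a polarized variation of Hodge structure of weight two on a smooth connected variety $T$, with $h^{2,0}=p$. All our variations have an integral structure. The \emph{locus of Hodge classes} consists of the pairs $(t,\gamma)$ with $\gamma\in V_t$ rational and orthogonal to $F^2_t$. Its connected components are algebraic, and are finite and unramified over $T$ \cite{CDK}.

\begin{definition}
Trivialize $\V$ near $t_1$ and choose a local frame $\omega_1,\ldots,\omega_p$ of $F^2$. A Hodge class $(t_1,\gamma_1)$ is \emph{transversal} if the map $t\mapsto\big((\gamma_1,\omega_i(t))\big)_i\in\C^p$ is a submersion at $t_1$.
\end{definition}

Near a transversal class, the pairs $(t,\gamma)\in T\times V_{\C}$ with $\gamma\perp F^2_t$ form a manifold that submerses onto a neighborhood of $\gamma_1$. Choose a neighborhood in this manifold which is the product of a ball around $\gamma_1$ and a ball of dimension $\dim T-p$. We call its fiber over $\gamma$ the \emph{plaque} of $\gamma$.

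Now suppose that $\V$ is the vanishing cohomology of a smooth projective family of surfaces $Y_t\to X^{\circ}$. Along the locus of Hodge classes, a multiple of the class is represented by line bundles that move in algebraic families, by the theory of the relative Picard scheme. So \emph{$\phi$ is constant on each connected component of this locus}. For rational $\gamma$ near $\gamma_1$, let $\Phi(\gamma)\in\Griff(X)_{\Q}$ be the value of $\phi$ on the plaque of $\gamma$.

\begin{lemma}\label{lem:Phi}
Let $\sigma$ be the monodromy of $\V$ along a loop of transversal Hodge classes based at $(t_1,\gamma_1)$. For rational $\gamma$ close enough to $\gamma_1$ and rational $c$ close enough to $1$,
$$\Phi(c\gamma)=c\,\Phi(\gamma),\qquad \Phi(\sigma\gamma)=\Phi(\gamma).$$
\end{lemma}
\begin{proof}
The first equality holds because $\gamma$ and $c\gamma$ are Hodge at the same points. For the second, cover the loop by finitely many product neighborhoods as above. If $\gamma$ is close enough to $\gamma_1$, the successive plaques of its parallel transport meet. They join the plaque of $\gamma$ to that of $\sigma\gamma$ inside the locus of Hodge classes.
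\end{proof}

\subsection{Functional Transcendence}
We use three results. A point is \emph{Hodge generic} if its Mumford-Tate group is the generic one; such points are dense in the analytic topology.

\begin{enumerate}
\item[\textbf{(T1)}] (\cite[Theorem 1]{Andre}) For an admissible graded-polarizable variation of mixed Hodge structure, the connected monodromy group is a normal subgroup of the derived generic Mumford-Tate group. For a pure variation it is trivial only if the period map is constant.
\item[\textbf{(T2)}] (Ax-Schanuel, \cite[Theorem A]{BCFN}; cf.\ \cite{BT}) Let $P\to T$ be an algebraic principal $G$-bundle with a flat connection of Galois group $G$. Assume that no proper analytic subgroup of $G$ is Zariski dense. Let $\Gamma$ be an irreducible analytic set contained both in a horizontal leaf and in an algebraic subvariety of dimension less than $\dim\Gamma+\dim G$. Then $\Gamma$ projects into an irreducible subvariety of $T$ on which the Galois group is smaller than $G$.
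\item[\textbf{(T3)}] (Geometric Zilber-Pink, \cite[Theorem 3.1]{BKU}) For a polarized variation of Hodge structure whose adjoint generic Mumford-Tate group is simple, the atypical special subvarieties of positive period dimension are not Zariski dense.
\end{enumerate}

In (T2), analytic subgroups are connected, and the assumption holds if $G$ is connected and perfect. Our connections are regular, so the Galois group is the Zariski closure of the monodromy group. In (T3) we need only the following part of the definition. Suppose the period map to the Mumford-Tate domain $D$ is an immersion. If a special subvariety $Z$ is not atypical, then its own Mumford-Tate domain $D_Z$ satisfies $\textup{codim}_D D_Z\le\textup{codim}_T Z$.

\begin{lemma}\label{lem:AS}
Let $0\to K\to\E\to\V\to0$ be an admissible graded-polarizable variation on $T$, where $K$ is constant (possibly zero) and $\V$ is pure of even weight and of rank at least $5$. Assume that the period map of $\V$ is an immersion, and that the connected monodromy group of $\E$ is $G=\SO(V)\ltimes\Hom(V,K)$. Let $Z$ be a closed algebraic subset of the vector bundle $\E\otimes\cO_T$ that is stable under scaling. Let $t_0$ be Hodge generic, and let $v$ be a complex flat section near $t_0$ whose image in $V$ is not isotropic. Then
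$$\dim_{t_0}\{t: v(t)\in Z\}\le\max(0,\ \dim Z-\textup{rk}\,\E).$$
\end{lemma}
\begin{proof}
After a finite \'etale cover, the monodromy lies in $G$. Let $P\to T$ be the associated principal $G$-bundle of frames. Let $Q$ be the quadratic form pulled back from $V$, and let $c=Q(v)\ne0$. The group $G$ acts transitively on the quadric $\{Q=c\}$. Applying a frame to $v$ therefore maps $P$ onto the bundle of these quadrics, with fibers of dimension $\dim G-\textup{rk}\,\E+1$. As $Z$ is stable under scaling, $Z\cap\{Q=c\}$ has dimension less than $\dim Z$. So the preimage of $Z$ in $P$ has dimension at most $\dim Z-\textup{rk}\,\E+\dim G$.

Suppose that the inequality fails. By (T2), there is an irreducible subvariety $T'\ni t_0$ of positive dimension whose connected monodromy group $G'$ is smaller than $G$. Since $t_0$ is Hodge generic, (T1) shows that $G'$ is normal in $G$. Its image in the almost simple group $\SO(V)$ is nontrivial, because the period map is not constant on $T'$. So $G'$ maps onto $\SO(V)$. Taking commutators, we see that it contains $\Hom(V,K)$. Thus $G'=G$, a contradiction.
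\end{proof}

\begin{lemma}\label{lem:ZP}
Let $\V$ be as at the beginning of Section \ref{sec:locus}, with $\dim T>p>0$ and $h^{1,1}\ge5$. Assume that the period map is an immersion and that the connected monodromy group is $\SO(V)$. Then there is a proper Zariski closed subset $T_{\textup{at}}\subseteq T$ with the following property. If $(t_1,\gamma_1)$ is a transversal Hodge class and $t_1\notin T_{\textup{at}}$, then the loops of transversal Hodge classes based at $(t_1,\gamma_1)$ have connected monodromy group $\SO(\gamma_1^{\perp})$.
\end{lemma}
\begin{proof}
Let $T_{\textup{at}}$ be the Zariski closure of the subvarieties in (T3). The irreducible component of the locus of Hodge classes through $(t_1,\gamma_1)$ maps finitely onto a special subvariety $Z$ of codimension $p$. Its transversal points form a dense Zariski open subset. As $Z$ has positive dimension and is not contained in $T_{\textup{at}}$, we have $\textup{codim}_DD_Z\le p$.

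Here $D$ is the full period domain of $V$. The domain $D_Z$ lies in the period domain of $\gamma_1^{\perp}$, which has codimension $p$ in $D$. So it is open there, and the generic Mumford-Tate group of $Z$ contains $\SO(\gamma_1^{\perp})$. By (T1), the connected monodromy group is a nontrivial normal subgroup of $\SO(\gamma_1^{\perp})$, hence all of it.
\end{proof}

\section{Degeneration to a Double Cover}\label{sec:double}

\subsection{The Family}
Let $y$ be the tautological coordinate on the total space of $L$. To a triple $m=(s,g,\tau)\in H^0(L)\times H^0(L^2)\times\C$ we attach the surface
$$Y_m=\{y^2=g,\ s=\tau y\}\subseteq\textup{Tot}(L).$$
For $\tau\ne0$ it maps isomorphically to the member $\{s^2=\tau^2g\}$ of $|L^2|$. For $\tau=0$ it is the double cover $\pi:Y_m\to S$ of $S=\{s=0\}$, branched along $B=\{s=g=0\}$.

We remove the redundant parameters as follows. Fix a smooth $S_*\in|L|$. Choose an affine hyperplane $\A_1\subseteq H^0(L)$ that avoids $0$ and contains an equation of $S_*$. Choose an affine subspace $\A_2\subseteq H^0(L^2)$ that restricts isomorphically to an affine hyperplane of $H^0(S_*,L^2)$ avoiding $0$. Let $\eta_i$ be a basis of $H^0(\omega\otimes L)$, and let $\zeta_j\in H^0(\omega\otimes L^2)$ lift a basis of $H^0(S_*,\omega\otimes L^2)$. Define holomorphic $2$-forms on $Y_m$ by
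$$\omega_i^+=\Res\frac{2y\,\eta_i\wedge dy}{(y^2-g)(s-\tau y)},\qquad \omega_j^-=\Res\frac{\zeta_j\wedge dy}{(y^2-g)(s-\tau y)}.$$
For $\tau\ne0$ these are multiples of the residues of $s\eta_i/(s^2-\tau^2g)$ and $\zeta_j/(s^2-\tau^2g)$. So they lie in the vanishing cohomology whenever $Y_m$ is smooth. There are $p^+=h^0(\omega\otimes L)$ forms of the first kind, and $p=h^0(\omega\otimes L^2)$ forms in all.

Let $M\subseteq\A_1\times\A_2\times\C$ be the Zariski open set on which the following hold: $S$, $B$ and $Y_m$ are smooth and avoid $\Sigma$; the space $\A_2$ restricts isomorphically to an affine hyperplane of $H^0(S,L^2)$ avoiding $0$; and the $\omega_i^+,\omega_j^-$ form a basis of $V_{Y_m}^{2,0}$. Put $M_0=M\cap\{\tau=0\}$ and $M^*=M\setminus M_0$. The set $M_0$ contains points over $S_*$. By Lemma \ref{lem:count} applied to $L^2$,
\begin{equation}\label{eq:dimM}
\dim M=\dim|L^2|=p+e.
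\end{equation}
Let $U\subseteq|L^2|$ be the set of smooth members. The map $M^*\to U$ is \'etale. Indeed, a tangent vector in its kernel satisfies
$$2s\dot s-\tau^2\dot g-2\tau\dot\tau g=c\,(s^2-\tau^2g)$$
for some $c\in\C$. Restricting to $S$ gives $\dot g=0$ and $2\dot\tau=c\tau$. Then $2\dot s=cs$, so $c=0$ and the vector is zero.

Let $\V$ be the local system of vanishing cohomologies, on $M$ or on $U$. On $M_0$ it splits under the deck transformation into an orthogonal sum
$$\V=\V^+\oplus\V^-,\qquad V^+=\pi^*V_S,\qquad V^-=H^2(Y_m,\Q)^-.$$
There $\omega_j^-$ is anti-invariant, and $\omega_i^+=\pi^*\Res(\eta_i/s)$ for a suitable sign convention. Let $r^{\pm}=\dim V^{\pm}$. By Lemma \ref{lem:count}, we have $r^+\sim L^3$, $r^-\sim7L^3$ and $p\sim\frac43L^3$. So
\begin{equation}\label{eq:ranks}
r^->r^+,\qquad r^->2p.
\end{equation}
The involution $(\tau,y)\mapsto(-\tau,-y)$ preserves $\omega_i^+$ and induces the deck transformation over $M_0$. Hence the Gauss-Manin derivatives
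$$\omega_i'=\nabla_{\partial/\partial\tau}\,\omega_i^+\big|_{\tau=0}$$
are algebraic sections of $\V^-\otimes\cO_{M_0}$. The next lemma is proved in Appendix \ref{app:inf}.

\begin{lemma}\label{lem:inf}
\textup{(i)} The period maps of $\V$ on $U$ and of $\V^-$ on $M_0$ are immersions.

\textup{(ii)} At each point of $M_0$, the $p$ classes $\omega_i',\omega_j^-$ are linearly independent.
\end{lemma}

\begin{lemma}\label{lem:monodromy}
The connected monodromy group of $\V$ on $U$, and hence on $M^*$, is $\SO(V)$. That of $\V^-$ on each nonempty fiber of $M_0\to\A_1$ is $\SO(V^-)$.
\end{lemma}
\begin{proof}
Consider the affine space of sections of $L^2$ with prescribed nonzero values on $\Sigma$. The universal surface over it is an affine bundle over $X^{\circ}$. By the global invariant cycle theorem \cite{HodgeII}, the invariant classes in $H^2(Y,\Q)$ are exactly those coming from $X$. The singular members form an irreducible hypersurface, whose general point is a surface with one node. So the monodromy group is generated by conjugate Picard-Lefschetz reflections. Their vanishing cycles span the orthogonal complement of the invariants, which is $V$. Such a group is finite or Zariski dense in $\textup{O}(V)$ \cite[Section 4.4]{WeilII}. It is infinite by Lemma \ref{lem:inf}(i).

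For fixed $S$, the universal double cover over $H^0(S,L^2)$ is an affine bundle over $\textup{Tot}(L|_S)$. So its invariant classes form $\pi^*H^2(S,\Q)$, and the same argument applies to $V^-$. Restricting to $\A_2$ does not change the connected monodromy group, since $g$ and $c^2g$ define isomorphic covers.
\end{proof}

Thus Lemma \ref{lem:ZP} applies to $\V$ on $M^*$. Let $M_{\textup{at}}\subsetneq M$ be the closure of the subset that it provides.

\subsection{Making a Hodge Class Transversal}

\begin{proposition}\label{prop:double}
Let $\alpha\in V_{S_*}$ be a nonzero Hodge class, and let $z=\phi(S_*,\alpha)$. There is a transversal Hodge class $(m_1,\gamma_1)$ with $m_1\in M^*\setminus M_{\textup{at}}$, and a rational orthogonal decomposition $V_{m_1}=V^+\oplus V^-$ with $\dim V^{\pm}=r^{\pm}$, such that:
\begin{enumerate}
\item[(i)] $\gamma_1=a+\beta_1$, where $a\in V^+$ and $\beta_1\in V^-$ have negative squares;
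\item[(ii)] $\Phi(a+\beta)=2z$ for all rational $\beta\in V^-$ close to $\beta_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. The normal cone.} Consider the locus of Hodge classes for the smooth surfaces parameterized by $\A_1$. Take an irreducible component through $(S_*,\alpha)$. Let $\Lambda$ be a smooth dense Zariski open subset of it that meets no other component and lies over the image of $M_0$. On $\Lambda$ we have $\phi=z$, and we still write $\alpha$ for the tautological class. The variety
$$T=\Lambda\times_{\A_1}M_0$$
is smooth, connected, and immersed in $M_0$. By Lemmas \ref{lem:inf} and \ref{lem:monodromy}, Lemma \ref{lem:AS} applies to $\V^-$ on $T$, with $K=0$.

Near a point of $\Lambda$, extend $\alpha$ to a flat section over a ball in $\A_1$ and put
$$\theta_i(s)=2\big(\alpha,\Res(\eta_i/s)\big),\qquad 1\le i\le p^+.$$
The common zero set of the $\theta_i$ is $\Lambda$, but their ideal need not be reduced. Let $C\subseteq\Lambda\times\C^{p^+}$ be its normal cone. Locally, $C$ is the intersection of $\{\tau=0\}$ with the closure of
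\begin{equation}\label{eq:cone}
\{(s,\tau,w):\ \tau\ne0,\ \tau w=\theta(s)\}.
\end{equation}
It is stable under scaling, contains the zero section, and has dimension $\dim\A_1$.

The cone $C$ is algebraic. Indeed, $\alpha$ is an algebraic flat section of the de Rham bundle over $\Lambda$, by regularity of the Gauss-Manin connection. By the formal Poincar\'e lemma it extends uniquely to a flat section over the formal completion of $\A_1$ along the immersion $\Lambda\to\A_1$. So the $\theta_i$ are functions on this formal scheme, and the normal cone of their ideal can be computed there.

\emph{Step 2. Dividing the equations by $\tau$.} Let $t_0\in T$ be Hodge generic for $\V^-$, and let $m_0$ be its image in $M_0$. Trivialize $\V$ on a small ball $\Omega\subseteq M$ around $m_0$. This gives a decomposition $V=V^+\oplus V^-$ on all of $\Omega$. Put $a=\pi^*\alpha\in V^+$, so that $(a,a)<0$. For $\beta\in V^-_{\C}$ we can write
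\begin{equation}\label{eq:psi}
(a+\beta,\omega_i^+(m))=\theta_i(s)+\tau\,\psi_i(m,\beta),
\end{equation}
where $\psi_i$ is holomorphic and affine-linear in $\beta$. For $\tau=0$ we have $\psi_i=(\beta,\omega_i')$, because $\omega_i'$ is orthogonal to $a$.

Let $\widetilde\Omega\subseteq\Omega\times\C^{p^+}$ be the closure of the set defined by the conditions in \eqref{eq:cone}. Define
$$I=\big\{(m,w,\beta)\in\widetilde\Omega\times V^-_{\C}:\ \ w_i+\psi_i(m,\beta)=0,\ \ (a+\beta,\omega_j^-(m))=0\ \text{ for all }i,j\big\}.$$
By \eqref{eq:psi}, the class $a+\beta$ is orthogonal to $F^2_m$ at every point of $I$. Where $\tau\ne0$, the equations of $I$ are exactly these orthogonality conditions, up to the unit $\tau$.

The $p$ equations are affine-linear in $\beta$. Their linear parts are independent at $m_0$ by Lemma \ref{lem:inf}(ii), hence on $\Omega$ after shrinking. So $I\to\widetilde\Omega$ is an affine bundle of rank $r^--p$. By \eqref{eq:dimM}, the space $I$ has pure dimension $r^-+e$. Its open subset $\{\tau\ne0\}$ is dense and is cut out transversally.

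\emph{Step 3. The fiber over $\tau=0$.} Since $r^->2p$, there is a nonzero \emph{real} class $\beta_0\in V^-_{\R}$ orthogonal to all the $\omega_i'(m_0)$ and $\omega_j^-(m_0)$. It has type $(1,1)$, so $(\beta_0,\beta_0)<0$. The point $\xi_0=(m_0,0,\beta_0)$ lies in $I$. Consider
$$Z=\big\{(t,v)\in\V^-\otimes\cO_T:\ \ (v,\omega_j^-)=0\text{ for all }j,\ \ \big(-(v,\omega_i')\big)_i\in C_t\big\},$$
where $C_t$ is the fiber of $C$ over the image of $t$ in $\Lambda$. This set is closed, algebraic, and stable under scaling. By Lemma \ref{lem:inf}(ii), it is an affine bundle of rank $r^--p$ over $C\times_{\Lambda}T$. The latter has dimension $\dim\A_1+\dim\A_2=p+e-1$. So $\dim Z-r^-=e-1$.

The fiber through $\xi_0$ of the map $(\beta,\tau):I\to V^-_{\C}\times\C$ projects injectively to the set $\{t:\beta_0(t)\in Z\}$. By Lemma \ref{lem:AS}, it has dimension at most $e-1$ at $\xi_0$. This is where we use $e\ge1$.

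Choose holomorphic functions $\ell_1,\ldots,\ell_{e-1}$ vanishing at $\xi_0$, such that $\xi_0$ is isolated in its fiber of $\rho=(\beta,\tau,\ell_1,\ldots,\ell_{e-1})$. The source and the target have the same dimension. So $\rho$ restricts to a finite branched covering
$$\rho:I_0\to\mathcal B\times\Delta^e,$$
where $I_0$ is a neighborhood of $\xi_0$, $\mathcal B\subseteq V^-_{\C}$ is a small ball around $\beta_0$, and $\Delta^e$ is a polydisc around $0$.

\emph{Step 4. The value of $\phi$.} Let $\beta\in\mathcal B$ be rational. Then $a+\beta$ is a Hodge class at every point of $\rho^{-1}(\{\beta\}\times\Delta^e)$. Each irreducible component of this set has dimension at least $e$ and is finite over $\Delta^e$. It therefore maps onto $\Delta^e$, and so contains a point with $\tau=0$. At such a point $Y_m$ is a double cover of a surface parameterized by $\Lambda$, and $\pi_*(a+\beta)=2\alpha$. Since $\phi$ is constant in connected families,
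\begin{equation}\label{eq:value}
\phi(Y_m,a+\beta)=2z\qquad\text{for all }(m,w,\beta)\in I_0\text{ with }\beta\text{ rational}.
\end{equation}

The points of $I_0$ where $\tau=0$, or $m\in M_{\textup{at}}$, or $\rho$ is not a local biholomorphism, lie in a nowhere dense closed analytic subset. Its image under $\rho$ is a proper analytic subset of $\mathcal B\times\Delta^e$. Since $\beta_0$ is real, no proper analytic subset of $\mathcal B$ contains all the rational points of $\mathcal B$. So we can choose $(m_1,w_1,\beta_1)\in I_0$ outside the bad set, with $\beta_1$ rational. Put $\gamma_1=a+\beta_1$. At this point the projection $I\to V^-_{\C}$ is a submersion, which means that $(m_1,\gamma_1)$ is transversal. Claim (i) holds because $\mathcal B$ is small, and (ii) follows from \eqref{eq:value}.
\end{proof}

\section{The Griffiths Group Is Torsion}\label{sec:griff}

We first need a lemma in linear algebra.

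\begin{lemma}\label{lem:LA}
Let $V=V^+\oplus V^-$ and $\gamma_1=a+\beta_1$ be as in Proposition \ref{prop:double}. The elements $\sigma\in\SO(\gamma_1^{\perp})$ with $V^+\cap\sigma V^+=0$ form a nonempty Zariski open set.
\end{lemma}
\begin{proof}
The condition is open, and we work over $\C$. The plane spanned by $a$ and $\beta_1$ is definite. Let $u$ span the orthogonal complement of $\gamma_1$ in it, and put $W=\C u\oplus(V^+\cap a^{\perp})$. This is a nondegenerate subspace of $\gamma_1^{\perp}$ of dimension $r^+$, and $V^+\subseteq\C\gamma_1\oplus W$. Its orthogonal complement in $\gamma_1^{\perp}$ has dimension $r^--1\ge r^+$, by \eqref{eq:ranks}.

By Witt's theorem, some isometry $\sigma$ of $\gamma_1^{\perp}$ maps $W$ into this complement. Precomposing with the reflection in $u$ if necessary, we may assume $\det\sigma=1$. Then $V^+\cap\sigma V^+\subseteq\C\gamma_1$. As $\gamma_1\notin V^+$, the intersection is zero.
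\end{proof}

\begin{theorem}\label{thm:griff}
$\Griff(X)_{\Q}=0$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:generate}, it suffices to show that $z=\phi(S_*,\alpha)$ vanishes for every smooth $S_*\in|L|$ and every nonzero Hodge class $\alpha\in V_{S_*}$. Take $(m_1,\gamma_1)$ as in Proposition \ref{prop:double}. By Lemmas \ref{lem:ZP} and \ref{lem:LA}, there is a loop of transversal Hodge classes whose monodromy $\sigma$ satisfies $V^+\cap\sigma V^+=0$. Note that $\sigma\gamma_1=\gamma_1$.

Let $\textup{pr}^+$ be the orthogonal projection onto $V^+$. The rational linear map
$$V\to V^+\oplus V^+,\qquad v\mapsto(\textup{pr}^+v,\ \textup{pr}^+\sigma^{-1}v)$$
is surjective, because its adjoint $(x,x')\mapsto x+\sigma x'$ is injective. So there is a rational $v\in V^-$ with $\sigma^{-1}v\in a+V^-$.

Let $\varepsilon\ne0$ be a small rational number. Proposition \ref{prop:double}(ii) gives
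$$\Phi(\gamma_1+\varepsilon v)=2z.$$
On the other hand, $\gamma_1+\varepsilon\sigma^{-1}v=(1+\varepsilon)(a+\beta)$ for a rational $\beta\in V^-$ close to $\beta_1$. So Lemma \ref{lem:Phi} and Proposition \ref{prop:double}(ii) give
$$\Phi(\gamma_1+\varepsilon v)=\Phi(\gamma_1+\varepsilon\sigma^{-1}v)=(1+\varepsilon)\,\Phi(a+\beta)=2(1+\varepsilon)z.$$
Hence $z=0$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

It remains to treat the left term of \eqref{eq:BO}. Put $K=H^3(X,\Q)/N^1H^3(X,\Q)$. Dividing \eqref{eq:residue} by $N^1H^3(X,\Q)$, we obtain an admissible variation of mixed Hodge structure on $U$:
$$0\to K\to\E\to\V(-1)\to0.$$
The following lemma is a variant of the injectivity statement behind Schnell's tube theorem \cite{Schnell}.

\begin{lemma}\label{lem:tube}
The connected monodromy group of $\E$ is $\SO(V)\ltimes\Hom(V,K)$.
\end{lemma}
\begin{proof}
Let $G$ be the Zariski closure of the monodromy group. By Lemma \ref{lem:monodromy}, $G\cap\Hom(V,K)$ is stable under $\SO(V)$. So it equals $\Hom(V,K_0)$ for a subspace $K_0\subseteq K$. The group $G$ acts on $E/K_0$ through a reductive quotient. If $K_0\ne K$, there is therefore an invariant linear form on $E$ which is nonzero on $K$.

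By Lefschetz duality, this form is a monodromy invariant class in $H^3(X,Y;\Q)$. Its image $c\in H^3(X,\Q)$ is nonzero and orthogonal to $N^1H^3(X,\Q)$. Let $\ell$ be the intersection of $U$ with a general line, and let $\mathcal Y\to\ell$ be the family of surfaces over it. Since $\ell$ is an affine curve, the invariant class lifts to $H^3(X\times\ell,\mathcal Y;\Q)$. So the kernel of the restriction map
$$H^3(X,\Q)\oplus\big(H^2(X,\Q)\otimes H^1(\ell,\Q)\big)\to H^3(\mathcal Y,\Q)$$
contains an element with first component $c$. The two summands are pure of weights $3$ and $4$, so the kernel is the direct sum of its intersections with them. Thus $c$ vanishes on $\mathcal Y$.

As $\mathcal Y\to X$ is birational, $c\in N^1H^3(X,\Q)$. But $b_1(X)=0$, so the cup product polarizes $H^3(X,\Q)$ and is nondegenerate on every sub-Hodge structure. Hence $c=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:jacobi}
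$K=0$.
\end{proposition}
\begin{proof}
For large $k$, some smooth member of $|L|$ carries a nonzero vanishing Hodge class. For example, take a member $S$ containing a fixed smooth curve in $X^{\circ}$ of class $h^2$, where $h=\mu^*c_1(\cO(1))$. The difference between the class of the curve and $\frac1kh|_S$ lies in $V_S$, and its square tends to $-\infty$ with $k$. So Proposition \ref{prop:double} provides a transversal Hodge class $(t_1,\gamma_1)$ over $U$. Its plaques have dimension $e$.

Trivialize $\E$ near $t_1$. Let $s_t:V_{\R}\to E_{\R}$ be the real section that defines the topological Abel-Jacobi map of $Y_t$. It is continuous in $t$, and $s_t(\gamma)\in F^2_tE$ when $\gamma$ has type $(1,1)$ at $t$.

Suppose that $\gamma$ is rational. Along its plaque, a multiple of the corresponding cycle moves in an algebraic family, so its Abel-Jacobi image moves in a coset of $J_{\textup{alg}}(X)$. Hence $s_t(\gamma)\in E_{\R}$ is constant on the plaque. By continuity, the same holds for every real $\gamma$ near $\gamma_1$.

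Choose $t_0$ near $t_1$ that is Hodge generic for $\E$. Choose a real class $\gamma$ near $\gamma_1$ that has type $(1,1)$ at $t_0$. The flat section $v=s_{t_0}(\gamma)$ lies in $F^2$ along the whole plaque of $\gamma$, and $(\gamma,\gamma)\neq0$. The subbundle $Z=F^2(\E\otimes\cO_U)$ has corank $p+\frac12\dim K$, and $\dim U=p+e$. By Lemmas \ref{lem:AS}, \ref{lem:inf}(i) and \ref{lem:tube},
$$e\le\max\big(0,\ e-\tfrac12\dim K\big).$$
Since $e\ge1$, this forces $K=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:irregular}, we may assume $h^{1,0}(X)=0$. By Theorem \ref{thm:griff} and Proposition \ref{prop:jacobi}, both outer terms of \eqref{eq:BO} are torsion. So $\Hnr(X,\Z)$ is torsion. It is also torsion-free, as a consequence of the Merkurjev-Suslin theorem (\cite{BS}, \cite[Th\'eor\`eme 3.1]{CTV}). So it vanishes, and so does its quotient $\Griff(X)$.
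\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CY}]
Let $X$ be a resolution of $X'/G$. It has $p_g=0$ and Kodaira dimension at most zero. So $\Hnr(X,\Z)=0$, by Theorem \ref{thm:main} or, if $X$ is uniruled, by \cite{BS}. The endomorphism $\sum g_*$ of $\Hnr(X',\Z)$ is the trace to $\Hnr(X,\Z)$ followed by pullback. Hence it is zero, and it is also zero on the quotient $\Griff(X')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
The algebraically trivial cycles form a divisible subgroup of $\CH^2(X)$. By Theorem \ref{thm:main}, the quotient embeds in the finitely generated group $H^4(X,\Z)$.
\end{proof}

\appendix

\section{A moving lemma}\label{app:moving}

\begin{proposition}\label{prop:moving}
Let $z$ be a $1$-cycle on $X$ whose intersection number with each $\mu$-exceptional prime divisor is zero. Then $z$ is algebraically equivalent, with rational coefficients, to a combination of complete curves in $X^{\circ}$.
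\end{proposition}

We use Chow groups, and the isomorphism $\textup{ch}:(K_0)_{\Q}\cong\CH^*_{\Q}$, for regular schemes that are projective over a complete local ring \cite[Chapter 20]{Fulton}. For $x\in\Sigma$, let $R=\widehat{\cO}_{\Xb,x}$ and $X_R=X\times_{\Xb}\Spec R$.

\begin{lemma}\label{lem:local}
There is an algebraically trivial $1$-cycle $z_x$ on $\mu^{-1}(x)$, with rational coefficients, such that $z=z_x$ in $\CH^2(X_R)_{\Q}$.
\end{lemma}
\begin{proof}
A terminal threefold singularity has a finite cover that is smooth or is a one-parameter deformation of a Du Val singularity. After a finite base change, such a deformation has a projective simultaneous resolution; see \cite[Sections 4.3 and 5.3]{KM}. So there is a regular integral scheme $W_0$, with a projective, surjective and generically finite morphism to $\Spec R$, whose closed fiber has dimension at most one.

A globally generated bundle of rank at least two on $W_0$ has a section without zeros on the closed fiber, hence without any zeros. It follows that $K_0(W_0)$ is generated by line bundles. Applying the same remark to a sum of two globally generated line bundles, we see that all products of two first Chern classes vanish. Therefore $\CH^2(W_0)_{\Q}=0$.

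Now principalize on $W_0$ the ideal whose blow-up is $\mu$. This gives a sequence of blow-ups $W\to W_0$, whose centers are points and smooth curves in the closed fibers, and a generically finite projective morphism $f:W\to X_R$. By the blow-up formula,
$$\CH^2(W)_{\Q}=\bigoplus_j\CH_0(\Gamma_j)_{\Q},$$
where the $\Gamma_j$ are the centers. The degree of the $j$-th component of a class is minus its intersection number with the total transform $F_j$ of the $j$-th exceptional divisor. For the class $f^*z$ this number is $z\cdot f_*F_j=0$.

So $f^*z$ comes from zero-cycles of degree zero on the $\Gamma_j$. The pullbacks and pushforwards involved are defined on the Chow groups of the closed fibers, and they preserve algebraic equivalence there. Hence $f_*f^*z=\deg(f)\,z$ is represented by an algebraically trivial cycle on $\mu^{-1}(x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moving}]
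We pass from the completions to a Zariski neighborhood, in the spirit of \cite{KK}. Let $z'=z-\sum_xz_x$, and let $\xi\in K_0(X)_{\Q}$ be the class with $\textup{ch}(\xi)=z'$. Let $A$ be the semilocal ring of $\Xb$ at $\Sigma$, and let $\widehat A$ be its completion. By Lemma \ref{lem:local}, $\xi$ vanishes on $X_{\widehat A}$.

The schemes $\Spec A$ and $X_A$ have the common open subset $P=\Spec A\setminus\Sigma$. We apply excision and localization in nonconnective $K$-theory \cite[Theorems 7.1 and 7.4]{TT}. They identify the homotopy fibers of both
$$K(A)\to K(\widehat A)\qquad\text{and}\qquad K(X_A)\to K(X_{\widehat A})$$
with the homotopy fiber of $K(P)\to K(P_{\widehat A})$, by restriction. So $\mu^*$ identifies these two homotopy fibers with each other. In particular, $\xi|_{X_A}$ comes from $K_0(A)_{\Q}=\Q$. It has rank zero, so it vanishes.

Therefore $\xi$ vanishes on $\mu^{-1}(O)$ for some Zariski neighborhood $O$ of $\Sigma$, and $z'=0$ in $\CH^2(\mu^{-1}(O))_{\Q}$. By the localization sequence, $z'$ is rationally equivalent to a cycle on the closed subset $X\setminus\mu^{-1}(O)$, which lies in $X^{\circ}$.
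\end{proof}

\section{Infinitesimal computations}\label{app:inf}

We prove Lemma \ref{lem:inf}. Let $F$ be a smooth member of $|L|$ or $|L^2|$. For a fixed reflexive sheaf $\mathcal G$ on $\Xb$ we have $H^1(\Xb,\mathcal G(-F))=0$ when $k$ is large. So sections of $T_X|_F$ and $\Omega^2_X|_F$ extend to $X^{\circ}$. Since $\Xb$ is not uniruled and has irregularity zero, it has no nonzero vector fields. Holomorphic forms on $X^{\circ}$ extend to $X$ by \cite{GKKP}. Thus
\begin{equation}\label{eq:sections}
H^0(F,T_X|_F)=0,\qquad H^0(X,\Omega_X^2)\to H^0(F,\Omega^2_X|_F)\ \text{ is surjective}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:inf}\textup{(i)}]
We treat both cases together, using an exact sequence of vector bundles
$$0\to\mathcal T\to\mathcal A\to\mathcal N\to0$$
on a surface $F$. For $\V$ on $U$, take $F=Y$ and the normal sequence. So $\mathcal T=T_Y$, $\mathcal A=T_X|_Y$ and $\mathcal N=L^2|_Y$.

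For $\V^-$ on $M_0$, take $F=S$ and the invariant part of the pushforward of the normal sequence of $Y\subseteq\textup{Tot}(L)$. Then $\mathcal T=T_S(-\log B)$ and $\mathcal N=(L\oplus L^2)|_S$. The bundle $\mathcal A$ is an extension of $T_X|_S$ by the trivial line bundle spanned by $y\,\partial/\partial y$, and this vector field maps to $(0,2g)$.

In both cases the Kodaira-Spencer map is induced by the coboundary $H^0(\mathcal N)\to H^1(\mathcal T)$. By \eqref{eq:sections}, the kernel of the coboundary is $0$ in the first case and $\C\cdot(0,g)$ in the second. By the choice of $\A_1$ and $\A_2$, the Kodaira-Spencer map is injective in both.

Put $\kappa=(\omega\otimes L^2)|_F$. The $(2,0)$-part of the variation is the image $W$ of $H^0(\Xb,\omega\otimes L^2)$ in $H^0(\kappa)$. The bundle $\mathcal T\otimes\kappa$ is $\Omega^1_Y$ in the first case, and $\Omega^1_S(\log B)\otimes L^{-1}=(\pi_*\Omega^1_Y)^-$ in the second. So it suffices to show that cup product gives an injection
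$$H^1(\mathcal T)\to\Hom\big(W,H^1(\mathcal T\otimes\kappa)\big).$$
In both cases $\mathcal T^{\vee}\otimes K_F\cong\mathcal T\otimes\kappa^2$. By Serre duality, we must show that the multiplication map
$$W\otimes H^1(\mathcal T\otimes\kappa)\to H^1(\mathcal T\otimes\kappa^2)$$
is surjective.

Serre vanishing on $\Xb$ gives $H^1(F,\mathcal A\otimes\kappa^2)=0$. So $H^1(\mathcal T\otimes\kappa^2)$ is a quotient of $H^0(\mathcal N\otimes\kappa^2)$, and it is enough that $W\otimes H^0(\mathcal N\otimes\kappa)\to H^0(\mathcal N\otimes\kappa^2)$ be surjective. This holds because, for $j=1,2$, the maps
$$H^0(\Xb,\omega\otimes L^2)\otimes H^0(\Xb,\omega\otimes L^{2+j})\to H^0(\Xb,\omega^{\otimes2}\otimes L^{4+j})\to H^0(F,\kappa^2\otimes L^j)$$
are surjective, by Serre vanishing on $\Xb\times\Xb$ and on $\Xb$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:inf}\textup{(ii)}]
Let $Y=Y_m$ with $m\in M_0$, and let $\xi\in H^1(Y,T_Y)$ be the Kodaira-Spencer class of $\partial/\partial\tau$. The $\omega_j^-$ are independent and lie in $F^2$. The image of $\omega_i'$ in $F^1/F^2$ is the contraction $\xi\cdot\omega_i^+$. So it suffices to show that $\xi\cdot\pi^*\varphi\ne0$ in $H^1(Y,\Omega^1_Y)$ for every nonzero $\varphi\in V_S^{2,0}$.

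The threefold $\{y^2=g\}$ is smooth along $Y$. Inside it, $Y$ deforms as the divisor $s-\tau y=0$, with normal vector field $y\in H^0(Y,\pi^*L)$. The normal sequence of $Y$ in this threefold maps to the pullback of
\begin{equation}\label{eq:normal}
0\to T_S\to T_X|_S\to L|_S\to0.
\end{equation}
So the image of $\xi$ in $H^1(Y,\pi^*T_S)$ is $y\cdot\pi^*\epsilon$, where $\epsilon\in H^1(S,T_S\otimes L^{-1})$ is the extension class of \eqref{eq:normal}. It follows that $\xi\cdot\pi^*\varphi$ is the image of $\epsilon\cdot\varphi$ under the map
$$H^1(S,\Omega^1_S\otimes L^{-1})\to H^1(S,\Omega^1_S(\log B)\otimes L^{-1})=H^1(Y,\Omega^1_Y)^-.$$
This map is injective, since $H^0(B,L^{-1})=0$.

Tensoring \eqref{eq:normal} with $K_X$ gives
$$0\to\Omega^1_S\otimes L^{-1}\to\Omega^2_X|_S\to K_S\to0,$$
and $\epsilon\cdot\varphi$ is the coboundary of $\varphi$. If it vanishes, then by \eqref{eq:sections} the form $\varphi$ is the restriction of a holomorphic $2$-form on $X$. Then $\varphi$ is orthogonal to $V_S$, so $\varphi=0$.
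\end{proof}

\end{document}
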